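\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[equation]{Remarks}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fa}{\mathcal{F}_\alpha}
\newcommand{\LL}{L(\log L)^{1/2}}
\newcommand{\eps}{\varepsilon}
\newcommand{\no}[1]{\lVert #1\rVert}
\DeclareMathOperator{\BMO}{BMO}
\DeclareMathOperator{\VMO}{VMO}

\begin{document}

\title[Invariant measures of circle diffeomorphisms]
{Invariant Measures of Circle Diffeomorphisms: The endpoint case of the Katznelson--Ornstein theorem}
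\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katznelson and Ornstein proved that a circle diffeomorphism $f$ with rotation number of bounded type has an absolutely continuous invariant measure when $D\log Df\in L^p$ for some $p>1$. We show that this fails at $p=1$, for every such rotation number, and we find the exact threshold. Absolute continuity holds when $D\log Df\in \LL$. For every prescribed distribution of $D\log Df$ outside this class, the invariant measure of a generic $f$ is singular.

We also treat diffeomorphisms whose second derivative has one monotone peak. Their invariant measure is absolutely continuous if and only if $Df$ satisfies a square Dini condition at the peak. This gives explicit counterexamples at $p=1$.
\end{abstract}
\maketitle

\section{Introduction}
\noindent This paper determines how much integrability of the second derivative is needed for a circle diffeomorphism to have an absolutely continuous invariant measure. For irrational $\alpha$, let $\Fa$ be the set of orientation preserving $C^1$ diffeomorphisms $f$ of $\T=\R/\Z$ with rotation number $\alpha$ for which $\log Df$ is absolutely continuous. The integrable function
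\[
N_f:=D\log Df
\]
is called the nonlinearity of $f$. By Denjoy's theorem, $f$ is topologically conjugate to the rotation by $\alpha$. The conjugacy is absolutely continuous exactly when the unique invariant probability measure $\mu_f$ is.

Hawkins and Schmidt \cite{HS} showed that $\mu_f$ can be singular for $f\in C^2$ whenever the partial quotients of $\alpha$ are unbounded. For $\alpha$ of bounded type, Herman \cite{H86} proved absolute continuity when $N_f\in L^p$ for some $p>1$ and $f$ is close to the rotation, and Katznelson and Ornstein \cite{KO} removed the closeness assumption. Their condition has since become a standard hypothesis in the subject. We refer to \cite{ADK} for variants, including conditions of Zygmund type, and to \cite{LW} for recent work in the class $C^2$. On the other side, a single jump of $Df$ makes the invariant measure singular \cite{DK}, see also \cite{AM}.

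The case $p=1$, that is, the class $\Fa$ itself, lies between these results and to our knowledge has remained open. Navas \cite{N} proved that every $f\in\Fa$ has conjugates with arbitrarily small $\no{N_f}_1$, and that the iterates $f^{q_n}$ along the denominators of $\alpha$ tend to the identity in $C^1$. In these respects such maps behave like smooth ones. Our main result shows that their invariant measure can nevertheless be singular, and it identifies all distributions of $N_f$ for which this happens.

We write $L^1_0$ for the integrable functions on $\T$ with mean zero. The map $f\mapsto N_f$ is a bijection from $\Fa$ onto $L^1_0$, see Lemma~\ref{param.lem}. For $g\in L^1_0$, let $\mathcal R(g)$ be the set of functions with the same distribution as $g$. It is a complete metric space in the $L^1$ distance.

\begin{theorem}\label{main.thm}
Let $\alpha$ be of bounded type and let $g\in L^1_0$.
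\begin{itemize}
\item[(a)] Suppose that $\int_\T |g|\sqrt{\log(e+|g|)}<\infty$. Then for every $f\in\Fa$ with $N_f\in\mathcal R(g)$ the measure $\mu_f$ is absolutely continuous, and its density $w$ satisfies $\int_\T w^p<\infty$ for all $p\in\R$.
\item[(b)] Suppose that $\int_\T |g|\sqrt{\log(e+|g|)}=\infty$. Then the nonlinearities $N_f\in\mathcal R(g)$ of those $f\in\Fa$ for which $\mu_f$ is singular form a dense $G_\delta$ subset of $\mathcal R(g)$.
\end{itemize}
\end{theorem}

\begin{remarks}
(1) Multiplying $g$ by a small constant in (b) shows that Herman's local theorem also fails at $p=1$.\\
(2) Together with \cite{HS}, the theorem settles the question for all irrational rotation numbers and all rearrangement invariant spaces, see Corollary~\ref{spaces.cor}.
\end{remarks}

Parts (a) and (b) are proved in Theorems~\ref{ac.thm} and~\ref{sing.thm}. Let $h$ conjugate the rotation to $f$. We measure $\log Dh$ by a square function norm $B$ of its heat extension. A duality argument for the cohomological equation and an exponential estimate along the heat flow give, for smooth $f$,
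\[
B\le C\no{N_f}_{\LL}+C\no{N_f}_1\,B .
\]
After a smooth change of coordinates the last term can be absorbed, and (a) follows by approximation. This replaces the martingale argument of \cite{KO}. For (b) we move the large values of the nonlinearity to the places where a lacunary sum, read in the coordinate $h^{-1}$, is large. Doing so changes $h$, so the rearrangement is obtained from a fixed point theorem.

Our second result decides between the two alternatives for individual maps. Suppose that $N_f$ is bounded apart from one monotone peak at the origin. Theorem~\ref{break.thm} states that $\mu_f$ is absolutely continuous if and only if
\begin{equation}\label{dini.eq}
\int_0^{1/2}|Df(t)-Df(-t)|^2\,\frac{dt}{t}<\infty .
\end{equation}
For example, let $\alpha$ be of bounded type and $\gamma>0$, and let $f\in\Fa$ be smooth away from $0$, with
\[
\log Df(y)=\log Df(0)+\frac{\operatorname{sgn}y}{(\log(1/|y|))^{\gamma}}
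\]
near $0$. Then $\mu_f$ is singular if and only if $\gamma\le 1/2$.

Several of our tools have well known origins. The use of $\BMO$ estimates for the linear cohomological equation at this regularity goes back to Herman and Y.~Meyer, see \cite{H86}. The space $\LL$ is the one in Zygmund's inequality for lacunary Fourier coefficients \cite{Z}. Lemma~\ref{exp.lem} is a semigroup form of the exponential square estimate of Chang, Wilson and Wolff \cite{CWW}. The identity behind it is the exponential counterpart of the heat flow identity used for $A_\infty$ weights in \cite{FKP,BES}. The change of coordinates in Lemma~\ref{navas.lem} is due to Navas \cite{N}.

\section{Notation}
\noindent Functions on $\T$ are real valued, with the exception of $\mathrm e(x):=e^{2\pi ix}$. We write $|E|$ for Lebesgue measure, $\fint_E$ for the average over $E$, and $\no{x}_\T$ for the distance from $x$ to $\Z$.

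\begin{definition}[Bounded type]
The number $\alpha$ is of bounded type if
\[
\kappa:=\inf_{k\ge1}k\no{k\alpha}_\T>0 .
\]
\end{definition}

Such an $\alpha$ is fixed until Section~\ref{remarks.sec}. Unless stated otherwise, $C$ denotes constants depending only on $\kappa$. The convergents $p_n/q_n$ of $\alpha$ satisfy $q_0=1$, $|q_n\alpha-p_n|<1/q_{n+1}$ and $q_{n+2}\ge 2q_n$. In particular $q_{n+1}\le q_n/\kappa$, and the integers $k_n:=q_{4n}$, $n\ge1$, satisfy
\begin{equation}\label{kn.eq}
4\le k_{n+1}/k_n\le\kappa^{-4},\qquad k_n\no{k_n\alpha}_\T\le1 .
\end{equation}

For $f\in\Fa$ we put $H(y):=\mu_f([0,y])$. By Denjoy's theorem $H$ is a homeomorphism of $\T$ fixing $0$, and $h:=H^{-1}$ satisfies
\begin{equation}\label{conj.eq}
h(x+\alpha)=f(h(x)).
\end{equation}
Thus $\mu_f(E)=|H(E)|$. We also set $m(E):=|h(E)|$. When $h$ is absolutely continuous we write $u:=\log Dh$, so that $dm=e^u\,dx$. We often drop the subscript from $N_f$ and $\mu_f$.

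We use the following classical results.
\begin{itemize}
\item[(F1)] The rotation number is continuous in the uniform topology. For each orientation preserving homeomorphism $f_0$ there is exactly one $\theta\in\T$ such that $f_0+\theta$ has rotation number $\alpha$ \cite[Section 11.1]{KH}.
\item[(F2)] Every $f\in\Fa$ is ergodic with respect to Lebesgue measure \cite[Section 12.7]{KH}.
\item[(F3)] If $f\in\Fa$ is $C^\infty$, then $h$ is a $C^\infty$ diffeomorphism \cite{H79}.
\end{itemize}
The first two hold for every irrational $\alpha$.

\begin{definition}[The Zygmund class]
Let $g^*$ be the non-increasing rearrangement of $|g|$ on $(0,1)$. We set
\[
\no{g}_Z:=\int_0^1g^*(s)\sqrt{\log(e/s)}\,ds .
\]
This is a translation invariant norm on $Z:=\LL$, the space of functions with $\int_\T|g|\sqrt{\log(e+|g|)}<\infty$.
\end{definition}

Let $P_t$ be convolution of periodic functions with $\phi_t(x):=(4\pi t)^{-1/2}e^{-x^2/4t}$.

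\begin{definition}[Heat seminorm]
For $v\in L^1(\T)$ we set
\[
\omega_v(t):=\no{DP_tv}_\infty,\qquad [v]:=\Big(\int_0^\infty\omega_v(t)^2\,dt\Big)^{1/2}.
\]
We denote by $\mathcal T$ the set of $F\in C^\infty(\T)$ with mean zero and $[F]\le1$. For $f\in\Fa$ we put $B(f):=[u]$ if $h$ is absolutely continuous and $u\in L^1$, and $B(f):=\infty$ otherwise.
\end{definition}

The function $\omega_v$ is non-increasing, and $[v]<\infty$ for smooth $v$. We close this section with two facts about $\Fa$.

\begin{lemma}\label{param.lem}
The map $f\mapsto N_f$ is a bijection from $\Fa$ onto $L^1_0$. If $N_{f_j}\to N_f$ in $L^1$, then $\mu_{f_j}\to\mu_f$ weakly, and $H_j\to H$, $h_j\to h$ uniformly.
\end{lemma}
\begin{proof}
A function $N\in L^1_0$ determines $Df$ as the multiple of $\exp\int_0^yN$ with integral one. It then determines $f$ by (F1). If $N_{f_j}\to N_f$, then $Df_j\to Df$ uniformly. Every subsequential limit of $f_j$ has derivative $Df$ and rotation number $\alpha$, so $f_j\to f$ uniformly. Every weak limit of $\mu_{f_j}$ is therefore $f$-invariant, and so equals $\mu_f$. The last assertion holds because $H$ is continuous and strictly increasing.
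\end{proof}

\begin{lemma}[Navas \cite{N}]\label{navas.lem}
Let $f\in\Fa$ and $\eta>0$. There is an orientation preserving $C^\infty$ diffeomorphism $\Theta$ with $\Theta(0)=0$ such that $\tilde f:=\Theta f\Theta^{-1}$ satisfies $\no{N_{\tilde f}}_1\le\eta$.
\end{lemma}
\begin{proof}
Every smooth $b$ with mean zero equals $D\log D\Theta$ for such a $\Theta$, and then
\begin{equation}\label{cocycle.eq}
(N_{\tilde f}\circ\Theta)\,D\Theta=N_f+(b\circ f)Df-b .
\end{equation}
So it suffices to show that $N_f$ is in the $L^1$ closure of the functions $(b\circ f)Df-b$. If $a\in L^\infty$ annihilates all of them, then $a\circ f^{-1}-a$ is almost everywhere equal to a constant $c$. Since $a\circ f^{-n}-a=nc$ is bounded, $c=0$. By (F2) the function $a$ is constant, so it annihilates $N_f$. The Hahn--Banach theorem finishes the proof.
\end{proof}

\section{Quantitative estimates on the conjugacy}
\noindent Suppose that $h$ is absolutely continuous and $u\in L^1$. Differentiating \eqref{conj.eq} gives
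\[
u(x+\alpha)-u(x)=\log Df(h(x))\quad\text{a.e.}
\]
The right hand side is absolutely continuous, with derivative $(N\circ h)Dh$. Taking Fourier coefficients and substituting $y=h(x)$, we obtain
\begin{equation}\label{fourier.eq}
2\pi ik\,(\mathrm e(k\alpha)-1)\,\hat u(k)=\int_\T N(y)\,\mathrm e(-kH(y))\,dy,\qquad k\in\Z .
\end{equation}
The first subsection uses this identity to bound $u$ in terms of $N$, and the second to bound $N$ in terms of $u$. Both need the following estimate.

\begin{lemma}\label{exp.lem}
Let $v\in L^1(\T)$ with $[v]<\infty$. Then
\begin{equation}\label{expglobal.eq}
\int_\T e^v\le\exp\Big(\int_\T v+[v]^2\Big).
\end{equation}
If $I$ is an arc of length $\ell\in(0,1]$ and $x\in I$, then
\begin{equation}\label{explocal.eq}
\fint_I e^{v-P_{\ell^2}v(x)}\le5\exp\Big(\int_0^{\ell^2}\omega_v^2\Big)\le 5e^{[v]^2}.
\end{equation}
\end{lemma}
\begin{proof}
We have the identity
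\[
(\partial_s-D^2)e^{P_sv}=-|DP_sv|^2e^{P_sv}.
\]
Hence $\Phi(s):=P_{t-s}(e^{P_sv})(x)$ satisfies $\Phi'\ge-\omega_v^2\Phi$ on $(0,t)$, so that $\Phi(s)\le\Phi(t)\exp\int_s^t\omega_v^2$. Letting $s\to0$ and using Fatou's lemma,
\[
P_t(e^v)(x)\le\exp\Big(P_tv(x)+\int_0^t\omega_v^2\Big).
\]
The limit $t\to\infty$ gives \eqref{expglobal.eq}. The choice $t=\ell^2$ gives \eqref{explocal.eq}, because $\phi_{\ell^2}\ge1/(5\ell)$ on $[-\ell,\ell]$.
\end{proof}

We record three consequences. Applying \eqref{expglobal.eq} to $\pm\lambda F/2$ gives
\begin{equation}\label{tail.eq}
|\{|F|>\lambda\}|\le2e^{-\lambda^2/4},\qquad F\in\mathcal T,\ \lambda>0 .
\end{equation}
Next, let $B=B(f)<\infty$. Since $\int e^u=1$, Jensen's inequality and \eqref{expglobal.eq} give $-B^2\le\int u\le0$. Applying \eqref{expglobal.eq} to multiples of $u$, we get
\begin{equation}\label{moments.eq}
\no{Dh}_2\le e^{2B^2},\qquad \int_\T(Dh)^p\le e^{(p^2+|p|)B^2}\quad(p\in\R).
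\end{equation}
In particular $Dh>0$ almost everywhere. Thus $\mu$ has the density $w=1/(Dh\circ H)$, and $\int w^p=\int(Dh)^{1-p}<\infty$ for all $p$. Finally, \eqref{explocal.eq} applied to $\pm u/\delta$ with $\delta^2=\int_0^{\ell^2}\omega_u^2$ gives $\fint_I|u-P_{\ell^2}u(x)|\le4\delta$. Hence $u\in\VMO$ and $\no{u}_{\BMO}\le8B$.

\subsection{Case of nonlinearity in $\LL$}
The small divisors enter through the smooth real valued kernel
\[
G_t(x):=\sum_{k\ne0}\frac{e^{-4\pi^2k^2t}}{\mathrm e(k\alpha)-1}\,\mathrm e(kx),\qquad t>0 .
\]
Note that $P_sG_t=G_{s+t}$.

\begin{lemma}\label{kernel.lem}
For all $t>0$ we have $\no{DG_t}_\infty\le C/t$.
\end{lemma}
\begin{proof}
We have $|\mathrm e(k\alpha)-1|\ge4\no{k\alpha}_\T\ge4\kappa/|k|$, so for $t\ge1$ it is enough to sum absolute values. Let $t=r^2<1$.

The points $k\alpha$ with $|k|\le L$ are $\kappa/(2L)$-separated in $\T$, and $0$ is one of them. This gives the standard bound $\sum_{0<|k|\le L}\no{k\alpha}_\T^{-2}\le CL^2$. By Parseval's identity and a dyadic decomposition,
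\begin{equation}\label{parseval.eq}
\no{D^iG_t}_2^2\le C\sum_{n\ge0}2^{(2i+2)n}e^{-4^nr^2}\le Cr^{-2i-2},\qquad i=1,2 .
\end{equation}

To pass to the supremum we use the elementary inequality
\begin{equation}\label{sampling.eq}
\sum_{z\in X}|\psi(z)|\le\delta^{-1}\no{\psi}_1+\no{D\psi}_1
\end{equation}
for $\delta$-separated subsets $X$ of $\R$ or $\T$. It follows by comparing $\psi(z)$ with its average over the interval of length $\delta$ centered at $z$. Fix $x$, and put $M:=\lceil1/r\rceil$ and $\delta:=\kappa/M\ge\kappa r/2$. The points $x+j\alpha+l$ with $0\le j<M$ and $l\in\Z$ are $\delta$-separated. Comparing Fourier coefficients, we have
\[
DG_t(z+\alpha)-DG_t(z)=\sum_{l\in\Z}D\phi_t(z+l).
\]
We telescope this identity and apply \eqref{sampling.eq} on $\R$. For $0\le j<M$ this gives
\[
|DG_t(x+j\alpha)-DG_t(x)|\le\delta^{-1}\no{D\phi_t}_{L^1(\R)}+\no{D^2\phi_t}_{L^1(\R)}\le Cr^{-2}.
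\]
Now we average over $j$, and use \eqref{sampling.eq} on $\T$ and then \eqref{parseval.eq}:
\[
|DG_t(x)|\le Cr^{-2}+\kappa^{-1}\no{DG_t}_1+M^{-1}\no{D^2G_t}_1\le Cr^{-2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{dual.lem}
There is a constant $A$, depending only on $\kappa$, such that the following holds. If $f\in\Fa$, $h$ is absolutely continuous and $u\in L^1$, then
\[
[u]\le A\sup_{F\in\mathcal T}\int_\T N\cdot(F\circ H).
\]
\end{lemma}
\begin{proof}
By \eqref{fourier.eq},
\begin{equation}\label{repr.eq}
DP_tu(x)=\int_\T G_t(x-H(y))N(y)\,dy .
\end{equation}
Let $x_t$ be the least point of $[0,1]$ at which $|DP_tu|$ is maximal. It is a lower semicontinuous, hence measurable, function of $t$. Fix $0<a<b<\infty$ such that $\Omega:=\no{\omega_u}_{L^2(a,b)}>0$, and put
\[
c(t):=\frac{DP_tu(x_t)}{\Omega},\qquad F(z):=\int_a^bc(t)\,G_t(x_t-z)\,dt .
\]
Then $\int_a^bc^2=1$, the function $F$ is smooth with mean zero, and \eqref{repr.eq} gives $\Omega=\int N\cdot(F\circ H)$. By Lemma~\ref{kernel.lem},
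\[
\omega_F(s)\le\int_a^b|c(t)|\,\no{DG_{s+t}}_\infty\,dt\le C\int_a^b\frac{|c(t)|}{s+t}\,dt .
\]
Hilbert's inequality states that the kernel $1/(s+t)$ has norm $\pi$ on $L^2(0,\infty)$. So $[F]\le\pi C=:A$, that is, $F/A\in\mathcal T$. It remains to let $a\to0$ and $b\to\infty$.
\end{proof}

The next lemma accounts for the composition with $H$. Its essential feature is that the term depending on $h$ is multiplied by the $L^1$ norm only.

\begin{lemma}\label{pair.lem}
Suppose that $h$ is absolutely continuous with $Dh\in L^2$. For $g\in Z$ and $F\in\mathcal T$,
\[
\int_\T|g|\,|F\circ H|\le3\no{g}_Z+3\no{g}_1\sqrt{\log\no{Dh}_2}.
\]
\end{lemma}
\begin{proof}
Note that $\no{Dh}_2\ge1$. By the Cauchy--Schwarz inequality and \eqref{tail.eq},
\[
|\{|F\circ H|>\lambda\}|=\int_{\{|F|>\lambda\}}Dh\le\sqrt2\,\no{Dh}_2\,e^{-\lambda^2/8}.
\]
Therefore $(F\circ H)^*(s)\le3\sqrt{\log(e/s)}+3\sqrt{\log\no{Dh}_2}$. The claim follows from the Hardy--Littlewood rearrangement inequality.
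\end{proof}

\begin{lemma}\label{lsc.lem}
If $f_j,f\in\Fa$ and $N_{f_j}\to N_f$ in $L^1$, then $B(f)\le\liminf B(f_j)$.
\end{lemma}
\begin{proof}
We may assume that $B(f_j)$ converges to a finite limit. By \eqref{moments.eq} the functions $Dh_j$ and $1/Dh_j$ are bounded in $L^2$. Since $h_j\to h$ uniformly, $h$ is absolutely continuous and $Dh_j\to Dh$ weakly in $L^2$. The functional $v\mapsto\int1/v$ on non-negative $L^2$ functions is convex, and it is lower semicontinuous by Fatou's lemma. It is thus weakly lower semicontinuous. Hence $1/Dh\in L^1$, and so $u\in L^1$. Now \eqref{repr.eq} holds for $f$ as well as for $f_j$. By Lemma~\ref{param.lem} it shows that $\omega_{u_j}(t)\to\omega_u(t)$ for each $t>0$. Another use of Fatou's lemma gives the claim.
\end{proof}

\begin{theorem}\label{ac.thm}
If $f\in\Fa$ and $N_f\in Z$, then $B(f)<\infty$. In particular Theorem~\ref{main.thm}(a) holds, and $\log Dh\in\VMO$. If in addition $\no{N_f}_1\le\eps:=1/(9A)$, then
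\begin{equation}\label{small.eq}
B(f)\le6A\no{N_f}_Z .
\end{equation}
\end{theorem}
\begin{proof}
First let $f$ be $C^\infty$ with $\no{N}_1\le\eps$. Then $B=B(f)$ is finite by (F3). Lemmas~\ref{dual.lem} and~\ref{pair.lem} and the first inequality in \eqref{moments.eq} give
\[
B\le3A\no{N}_Z+3\sqrt2\,A\no{N}_1B\le3A\no{N}_Z+\tfrac12B,
\]
which is \eqref{small.eq}.

Next let $N\in Z$ with $\no{N}_1\le\eps$. The smooth functions $P_{1/j}N\in L^1_0$ converge to $N$ in $L^1$. Their norms in $L^1$ and in $Z$ are at most those of $N$. So \eqref{small.eq} follows from the smooth case and Lemma~\ref{lsc.lem}.

For general $N\in Z$, take $\tilde f=\Theta f\Theta^{-1}$ from Lemma~\ref{navas.lem} with $\eta=\eps$. By \eqref{cocycle.eq} we have $N_{\tilde f}\in Z$, so $B(\tilde f)<\infty$. Since $h=\Theta^{-1}\circ\tilde h$, the map $h$ is absolutely continuous and $Dh$ is comparable to $D\tilde h$. Thus $Dh\in L^2$ and $u\in L^1$. Lemmas~\ref{dual.lem} and~\ref{pair.lem}, applied to $f$ itself, now give $B(f)<\infty$.
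\end{proof}

\subsection{Case of nonlinearity outside $\LL$}
We first show that a measure $\mu_f$ which is not singular obeys quantitative bounds. For an integer $K\ge1$, let $\mathcal M_K$ be the set of probability measures $\nu$ on $\T$ such that
\begin{equation}\label{MK.eq}
(|E|/K)^K\le\nu(E)\le K|E|^{1/K}\quad\text{for all Borel sets }E .
\end{equation}
This set is convex and contains Lebesgue measure. It is also weakly compact. Indeed, the upper bound passes to weak limits for open sets, the lower bound does so for closed sets, and regularity extends both to Borel sets.

\begin{lemma}\label{ainfty.lem}
Let $f\in\Fa$ and suppose that $\mu$ is not singular. Then there is an integer $K\ge1$ such that, for all arcs $I$ and Borel sets $E\subset I$,
\begin{equation}\label{ainfty.eq}
\frac{m(E)}{m(I)}\le K\Big(\frac{|E|}{|I|}\Big)^{1/K},\qquad
\frac{|E|}{|I|}\le K\Big(\frac{m(E)}{m(I)}\Big)^{1/K}.
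\end{equation}
In particular $\mu\in\mathcal M_K$.
\end{lemma}
\begin{proof}
The absolutely continuous part of $\mu$ is invariant and non-zero, so it equals $\mu$ by uniqueness. The set where its density is positive is invariant, so it has full measure by (F2). Hence $\mu$ is equivalent to Lebesgue measure, and so is $m$.

Given an arc $I$, let $q$ be the least of the denominators $q_n$ with $q\ge4/|I|$. Then $q\le4/(\kappa|I|)$. The points $j\alpha$ with $0\le j<q$ are $\kappa/q$-separated, and each multiple of $1/q$ is within $1/q$ of one of them. Therefore the arcs $I+j\alpha$, $0\le j<q$, cover $\T$, and they do so with multiplicity at most $R:=1+4/\kappa^2$. For $y,y'\in h(I)$ and $j<q$ we get Denjoy's distortion estimate
\[
|\log Df^j(y)-\log Df^j(y')|\le\sum_{i<j}\int_{h(I+i\alpha)}|N|\le R\no{N}_1 .
\]
Since $h(E+j\alpha)=f^j(h(E))$, it follows for $E\subset I$ that
\[
m(E+j\alpha)\ge e^{-R\no{N}_1}\,\frac{m(E)}{m(I)}\,m(I+j\alpha).
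\]
Put $E':=\bigcup_{j<q}(E+j\alpha)$. Summing over $j$ yields
\[
\frac{m(E)}{m(I)}\le Re^{R\no{N}_1}m(E'),\qquad\text{while}\qquad |E'|\le\frac4\kappa\,\frac{|E|}{|I|}.
\]
As $m$ is absolutely continuous, there is a $\delta>0$, independent of $I$, such that $|E|\le\delta|I|$ implies $m(E)\le m(I)/2$. This is the $A_\infty$ condition for the weight $Dh$. It implies a reverse H\"older inequality and an $A_p$ condition with $p<\infty$, see \cite{CF} or \cite[Chapter V]{S}. By H\"older's inequality these give the two estimates in \eqref{ainfty.eq}. Taking $I=\T$ and replacing $E$ by $H(E)$ gives \eqref{MK.eq} for $\mu$.
\end{proof}

\begin{lemma}\label{lac.lem}
Let $S(x)=\sum_nc_n\cos(2\pi k_nx)$ be a finite sum with $\sum c_n^2\le2$. Then $[S]\le2$. If $f\in\Fa$ and $\mu\in\mathcal M_K$, then
\[
\no{S\circ H}_1\le C_K,\qquad\Big|\int_\T N\cdot(S\circ H)\Big|\le C_K,
\]
where $C_K$ depends only on $K$.
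\end{lemma}
\begin{proof}
We have $\omega_S(t)\le\sum2\pi k_n|c_n|e^{-4\pi^2k_n^2t}$. Squaring, integrating and using \eqref{kn.eq},
\[
[S]^2\le\sum_{n,l}|c_n||c_l|\frac{k_nk_l}{k_n^2+k_l^2}\le\sum_{n,l}|c_n||c_l|4^{-|n-l|}\le4 .
\]
Thus $S/2\in\mathcal T$, and \eqref{tail.eq} gives $\mu(\{|S\circ H|>\lambda\})\le2e^{-\lambda^2/16}$. By \eqref{MK.eq} the Lebesgue measure of this set is at most $K(2e^{-\lambda^2/16})^{1/K}$, which bounds $\no{S\circ H}_1$.

Since $\mu$ is equivalent to Lebesgue measure, $h$ is absolutely continuous. Chebyshev's inequality gives $|\{u>\lambda\}|\le e^{-\lambda}$. For $E=\{u<-\lambda\}$ we have
\[
|E|=\mu(h(E))\le Km(E)^{1/K}\le Ke^{-\lambda/K}.
\]
Hence $\no{u}_2$ is bounded in terms of $K$. By \eqref{fourier.eq}, \eqref{kn.eq} and Bessel's inequality,
\[
\Big|\int_\T N\cdot(S\circ H)\Big|\le4\pi^2\sum_n|c_n||\hat u(k_n)|\le4\sqrt2\,\pi^2\no{u}_2 .\qedhere
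\]
\end{proof}

We apply this to the sums
\[
S_L(x):=\sqrt{2/L}\,\sum_{n=1}^L\cos(2\pi k_nx).
\]
By the central limit theorem of Salem and Zygmund \cite{SZ}, the distribution of $S_L$ on any fixed arc, with normalized Lebesgue measure, converges to the standard normal law as $L\to\infty$.

\begin{theorem}\label{sing.thm}
Let $g\in L^1_0\setminus Z$. For every $K$ the set
\[
\mathcal E_K:=\{N_f\in\mathcal R(g):f\in\Fa,\ \mu_f\in\mathcal M_K\}
\]
is closed and has empty interior in $\mathcal R(g)$. In particular Theorem~\ref{main.thm}(b) holds.
\end{theorem}
\begin{proof}
By Lemma~\ref{ainfty.lem}, the measure $\mu_f$ is singular exactly when it lies in no $\mathcal M_K$. So the last assertion follows from the first by Baire's theorem. Lemma~\ref{param.lem} shows that $\mathcal E_K$ is closed.

Suppose that $\mathcal E_K$ contains all $N\in\mathcal R(g)$ with $\no{N-N_0}_1<\eta$, for some $N_0\in\mathcal R(g)$ and $\eta>0$. Choose $\Lambda>0$ and $\delta\in(0,1)$ such that
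\[
J:=[0,\delta]\cup\{|N_0|>\Lambda\}\quad\text{satisfies}\quad2\int_J|N_0|<\eta .
\]
Every function obtained by rearranging $N_0$ within $J$ then belongs to $\mathcal E_K$. Put $\tau:=|J|$. For a function $v$, let $v^\downarrow$ be the non-increasing right continuous function on $(0,\tau)$ with the same distribution as $v|_J$; here no absolute value is taken. Put $Q:=N_0^\downarrow$.

\smallskip\noindent\emph{Step 1: a fixed point.}
Fix $L$. For $\nu\in\mathcal M_K$, the map $H_\nu(y):=\nu([0,y])$ is a homeomorphism, so $T_\nu:=S_L\circ H_\nu$ has finite level sets. Hence
\[
\rho_\nu(y):=|\{z\in J:T_\nu(z)>T_\nu(y)\}|
\]
is a measure preserving map from $J$ to $[0,\tau]$, and $T_\nu=T_\nu^\downarrow\circ\rho_\nu$ almost everywhere on $J$. Define $N^\nu:=Q\circ\rho_\nu$ on $J$ and $N^\nu:=N_0$ off $J$. Then $N^\nu\in\mathcal E_K$. Let $\Psi(\nu)\in\mathcal M_K$ be the invariant measure of the map in $\Fa$ with nonlinearity $N^\nu$.

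We claim that $\Psi$ is weakly continuous. If $\nu_j\to\nu$ in $\mathcal M_K$, then $T_{\nu_j}\to T_\nu$ uniformly. Since the level sets of $T_\nu$ are null, $\rho_{\nu_j}\to\rho_\nu$ pointwise. For every continuous $Q_0$ on $[0,\tau]$ we have $Q_0\circ\rho_{\nu_j}\to Q_0\circ\rho_\nu$ in $L^1(J)$. All these maps preserve measure, so
\[
\limsup_j\no{N^{\nu_j}-N^\nu}_1\le2\no{Q-Q_0}_{L^1(0,\tau)} .
\]
The right hand side can be made arbitrarily small, and Lemma~\ref{param.lem} proves the claim.

By the Schauder--Tychonoff theorem, $\Psi$ has a fixed point $\nu_L$. We write $N_L:=N^{\nu_L}$ and $T_L:=T_{\nu_L}$. The conjugacy $H$ of the map with nonlinearity $N_L$ is $H_{\nu_L}$, so Lemma~\ref{lac.lem} gives
\begin{equation}\label{upper.eq}
\no{T_L}_1\le C_K,\qquad
\int_0^\tau Q\,T_L^\downarrow+\int_{\T\setminus J}N_0T_L=\int_\T N_LT_L\le C_K .
\end{equation}

\smallskip\noindent\emph{Step 2: the tails of $T_L$ on $J$.}
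By \eqref{MK.eq}, the arc $H_{\nu_L}([0,\delta])$ contains $[0,\delta']$ with $\delta':=(\delta/K)^K$. Using \eqref{MK.eq} once more,
\[
|\{y\in J:\pm T_L(y)>\lambda\}|\ge\Big(\frac1K\,|\{x\in[0,\delta']:\pm S_L(x)>\lambda\}|\Big)^K .
\]
By the central limit theorem there is a $c\in(0,1)$, depending on $K$ and $\delta$, such that the limit of the right hand side is at least $ce^{-K\lambda^2}$ for all $\lambda\ge0$. Fix $0<s_0<\min\{c^2,\tau/2\}$ and put
\[
\lambda(s):=\Big(\frac{\log(1/s)}{2K}\Big)^{1/2}.
\]
For $s\le s_0$ we have $ce^{-K\lambda(s)^2}=c\sqrt s>s$. So for each $s\in(0,s_0]$ and all sufficiently large $L$,
\begin{equation}\label{lower.eq}
T_L^\downarrow(s)\ge\lambda(s),\qquad T_L^\downarrow(\tau-s)\le-\lambda(s).
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.}
Let $\Lambda'\ge\Lambda$ bound $|Q|$ on $[s_0,\tau-s_0]$. Then $Q\ge-\Lambda'$ on $(0,s_0)$ and $Q\le\Lambda'$ on $(\tau-s_0,\tau)$. By \eqref{lower.eq} with $s=s_0$, for large $L$ the function $T_L^\downarrow$ is positive on the first of these intervals and negative on the second. Therefore \eqref{upper.eq} implies
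\[
\int_0^{s_0}\Big(Q_+(s)\,T_L^\downarrow(s)+Q_-(\tau-s)\,|T_L^\downarrow(\tau-s)|\Big)ds
\le C_K+\Lambda'\no{T_L}_1\le(1+\Lambda')C_K .
\]
By \eqref{lower.eq} and Fatou's lemma,
\[
\int_0^{s_0}\big(Q_+(s)+Q_-(\tau-s)\big)\sqrt{\log(1/s)}\,ds<\infty .
\]
Up to null sets, $Q_+(s)$ and $Q_-(\tau-s)$ are the non-increasing rearrangements of the positive and negative parts of $N_0|_J$. As $N_0$ is bounded off $J$, we conclude that $N_0\in Z$. This contradicts $g\notin Z$.
\end{proof}

\section{An application to diffeomorphisms with a weak break}
\noindent At a break point of a circle homeomorphism the derivative jumps, so the nonlinearity has an atom. We now replace the atom by an integrable peak. We identify $\T$ with $[-1/2,1/2)$.

\begin{definition}[Weak break]
A \emph{peak} is an integrable function $W\ge0$ which is non-decreasing on $[-1/2,0)$ and non-increasing on $(0,1/2)$. We say that $f\in\Fa$ has a \emph{weak break} at $0$ if $N_f=\sigma W+N_0$, where $W$ is a peak, $\sigma\in\{-1,1\}$ and $N_0\in L^\infty$.
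\end{definition}

For a peak $W$ and $\lambda>0$, the set $I_\lambda:=\{W>\lambda\}\cup\{0\}$ is an interval, and $W=\int_0^\infty1_{I_\lambda}\,d\lambda$ away from $0$. Values of $\lambda$ with $|I_\lambda|=0$ will be ignored. We define
\[
\beta(t):=\int_{\{\lambda:\,|I_\lambda|\le t\}}|I_\lambda|\,d\lambda,\qquad
\mathcal D(W):=\Big(\int_0^1\beta(t)^2\,\frac{dt}t\Big)^{1/2}.
\]
The function $\beta$ is non-decreasing on $(0,\infty)$ and bounded by $\no{W}_1$.

\begin{lemma}\label{dini.lem}
Let $f$ have a weak break at $0$ with peak $W$. Then condition \eqref{dini.eq} is equivalent to each of
\[
\int_0^{1/2}\Big(\int_{-t}^tW\Big)^2\frac{dt}t<\infty\qquad\text{and}\qquad\mathcal D(W)<\infty .
\]
\end{lemma}
\begin{proof}
The first equivalence holds because $|Df(t)-Df(-t)|$ is comparable to $|\int_{-t}^tN_f|=\int_{-t}^tW+O(t)$. For the second, note that $I_\lambda\subset[-t,t]$ when $|I_\lambda|\le t$. Hence
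\[
0\le\int_{-t}^tW-\beta(t)\le2r(t),\qquad r(t):=t\,|\{\lambda>0:|I_\lambda|>t\}| .
\]
We have $r\le\no{W}_1$ and $\int_0^1r(t)\,dt/t=\no{W}_1$, so $r\in L^2(dt/t)$.
\end{proof}

For peaks we have the following counterpart of Lemma~\ref{pair.lem}.

\begin{lemma}\label{peak.lem}
Let $f\in\Fa$ with $B=B(f)<\infty$. For every peak $W$ and every $F\in\mathcal T$,
\[
\Big|\int_\T W\cdot(F\circ H)\Big|\le C\big(\mathcal D(W)+(1+B)\no{W}_1\big).
\]
\end{lemma}
\begin{proof}
The arc $I:=H(I_\lambda)$ contains $0$. Let $\ell=\ell_\lambda$ be its length. We apply \eqref{explocal.eq} with $x=0$ to $2u$ and to $-u$. Since $\fint_Ie^u\ge(\fint_Ie^{-u})^{-1}$, we obtain
\[
\Big(\fint_Ie^{2u}\Big)^{1/2}\le5^{3/2}e^{3B^2}\fint_Ie^u .
\]
Let $\tilde F:=F-P_{\ell^2}F(0)$ and $s\in\R$. By the inequalities of Jensen and Cauchy--Schwarz, and by \eqref{explocal.eq} for $2sF$,
\[
\exp\Big(s\fint_{I_\lambda}\tilde F\circ H\Big)\le\frac{\fint_Ie^{s\tilde F}e^u}{\fint_Ie^u}\le25\,e^{3B^2+2s^2}.
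\]
The choices $s=\pm(1+B)$ give
\begin{equation}\label{average.eq}
\Big|\fint_{I_\lambda}F\circ H-P_{\ell^2}F(0)\Big|\le6(1+B).
\end{equation}

Since $F$ has mean zero and $\omega_F$ is non-increasing, $|P_1F(0)|\le\omega_F(1)\le1$. Moreover $\no{D^2P_tF}_\infty\le Ct^{-1/2}\omega_F(t/2)$. The heat equation thus gives
\[
|P_{\ell^2}F(0)|\le1+C\int_{\ell^2}^1\omega_F(t/2)\,\frac{dt}{\sqrt t}.
\]
By \eqref{moments.eq} we have $|I_\lambda|=m(I)\le e^{2B^2}\ell^{1/2}$. So $\ell_\lambda^2\le t$ implies $|I_\lambda|\le e^{2B^2}t^{1/4}$. By Fubini's theorem and the Cauchy--Schwarz inequality,
\begin{align*}
\int_0^\infty|I_\lambda|\,|P_{\ell_\lambda^2}F(0)|\,d\lambda
&\le\no{W}_1+C\int_0^1\omega_F(t/2)\,\beta(e^{2B^2}t^{1/4})\,\frac{dt}{\sqrt t}\\
&\le\no{W}_1+C\Big(\int_0^{e^{2B^2}}\beta(s)^2\,\frac{ds}s\Big)^{1/2}\\
&\le\no{W}_1+C\big(\mathcal D(W)^2+2B^2\no{W}_1^2\big)^{1/2}.
\end{align*}
Since $\int W\cdot(F\circ H)=\int_0^\infty|I_\lambda|\fint_{I_\lambda}F\circ H\,d\lambda$, this and \eqref{average.eq} prove the lemma.
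\end{proof}

\begin{theorem}\label{break.thm}
Let $\alpha$ be of bounded type and let $f\in\Fa$ have a weak break at $0$. If \eqref{dini.eq} holds, then $\mu_f$ is absolutely continuous, and all real powers of its density are integrable. Otherwise $\mu_f$ is singular.
\end{theorem}
\begin{proof}
Assume \eqref{dini.eq}. Multiplying $W$ by the indicator of a small interval centered at $0$ changes it by a bounded function. So we are free to make its support and its $L^1$ norm as small as we wish.

We first check that the hypotheses are preserved by the conjugation in Lemma~\ref{navas.lem}. Once the support of $W$ is small, $\tilde W:=(W\circ\Theta^{-1})/D\Theta(0)$ is a peak. By \eqref{cocycle.eq}, the function $(N_{\tilde f}-\sigma\tilde W)\circ\Theta$ differs from $\sigma W\cdot(1/D\Theta-1/D\Theta(0))$ by a bounded function. The latter is bounded too, since $|y|W(y)\le\no{W}_1$. Moreover $\int_{-t}^t\tilde W\le M\int_{-Mt}^{Mt}W$ for small $t$, with $M$ depending on $\Theta$. By Lemma~\ref{dini.lem}, $\tilde f$ satisfies \eqref{dini.eq}. The conclusion is also invariant under smooth conjugation. We may thus assume that
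\[
\no{N_f}_1\le\eta,\qquad\no{W}_1\le\eta,\qquad\mathcal D(W)<\infty,
\]
where $\eta\in(0,1)$ will be chosen in terms of $\kappa$.

Put $W_j:=\min\{W,j\}$ and $g_j:=N_0+\sigma\int(W-W_j)$. Then $W_j$ is a peak with $\mathcal D(W_j)\le\mathcal D(W)$. Also $\no{g_j}_1\le3\eta$ and $\no{g_j}_Z\le\no{N_0}_Z+C$. The functions $\sigma W_j+g_j$ are bounded, have mean zero and converge to $N_f$ in $L^1$. Let $f_j\in\Fa$ have these nonlinearities. By Theorem~\ref{ac.thm}, each $B_j:=B(f_j)$ is finite. Lemmas~\ref{dual.lem}, \ref{pair.lem} and~\ref{peak.lem} together with \eqref{moments.eq} give
\[
B_j\le C\big(1+\no{N_0}_Z+\mathcal D(W)\big)+C\eta B_j .
\]
For $C\eta\le1/2$ the sequence $B_j$ is bounded. Lemma~\ref{lsc.lem} then gives $B(f)<\infty$, and the first assertion follows from \eqref{moments.eq}.

Conversely, suppose that $\mu_f$ is not singular, and take $K$ from Lemma~\ref{ainfty.lem}. In the rest of the proof, $C_f$ denotes constants that may depend on $f$ and $W$. Let $S=\sum c_n\cos(2\pi k_n\,\cdot)$ be a finite sum with $c_n\ge0$ and $\sum c_n^2\le1$. Since $N_0$ is bounded, Lemma~\ref{lac.lem} gives
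\begin{equation}\label{WS.eq}
\int_\T W\cdot(S\circ H)\le C_f .
\end{equation}
As before, let $I=H(I_\lambda)$ and $\ell=|I|$. By \eqref{explocal.eq} for $\pm S$, the subset of $I$ where $|S-P_{\ell^2}S(0)|>s$ has Lebesgue measure at most $10e^{4-s}|I|$. By \eqref{ainfty.eq} its $m$-measure is at most $K(10e^{4-s})^{1/K}m(I)$. Integrating in $s$, we get
\[
\fint_{I_\lambda}S\circ H=\frac1{m(I)}\int_IS\,dm\ge P_{\ell^2}S(0)-C_f
=\sum_nc_ne^{-4\pi^2k_n^2\ell^2}-C_f .
\]
Put $t_n:=(Kk_n)^{-K}$. If $|I_\lambda|\le t_n$, then $\ell=\mu(I_\lambda)\le1/k_n$ by \eqref{MK.eq}. We multiply the last display by $|I_\lambda|$, integrate in $\lambda$ and use \eqref{WS.eq}. This yields
\[
e^{-4\pi^2}\sum_nc_n\beta(t_n)\le C_f .
\]
The coefficients were arbitrary, so $\sum\beta(t_n)^2<\infty$. By \eqref{kn.eq} and the monotonicity of $\beta$,
\[
\int_0^{t_1}\beta(t)^2\,\frac{dt}t\le\sum_n\beta(t_n)^2\log\frac{t_n}{t_{n+1}}\le4K\log(1/\kappa)\sum_n\beta(t_n)^2<\infty .
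\]
Hence $\mathcal D(W)<\infty$, and \eqref{dini.eq} holds by Lemma~\ref{dini.lem}.
\end{proof}

\section{Further Remarks}\label{remarks.sec}
\subsection{Other rotation numbers}
Call a linear space $X$ with $L^\infty(\T)\subset X\subset L^1(\T)$ rearrangement invariant if, together with each of its elements, it contains all functions with the same distribution.

\begin{corollary}\label{spaces.cor}
Let $\alpha$ be irrational and let $X$ be rearrangement invariant. Then $\mu_f$ is absolutely continuous for all $f\in\Fa$ with $N_f\in X$ if and only if $\alpha$ is of bounded type and $X\subset\LL$.
\end{corollary}
\begin{proof}
For bounded type this is Theorem~\ref{main.thm}; if $X\not\subset Z$, subtract the mean from an element of $X\setminus Z$. For any other $\alpha$, Hawkins and Schmidt \cite{HS} construct a $C^2$ diffeomorphism with rotation number $\alpha$ which has no $\sigma$-finite invariant measure equivalent to Lebesgue measure. Its nonlinearity is bounded. Its invariant probability measure is singular by the first paragraph of the proof of Lemma~\ref{ainfty.lem}, which holds for all irrational $\alpha$.
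\end{proof}

\subsection{Genericity}
Let $\alpha$ be of bounded type. Every ball in $L^1_0$ contains a function outside $Z$. By Theorem~\ref{sing.thm}, the closed sets $\{N_f:\mu_f\in\mathcal M_K\}$ therefore have empty interior in $L^1_0$. So a generic element of $\Fa$ has a singular invariant measure.

On the other hand, the dense $G_\delta$ set in Theorem~\ref{main.thm}(b) need not be all of $\mathcal R(g)$. Let $s_j:=\exp(-4^j)$ and consider the peak
\[
W:=\sum_{j\ge1}\frac{1}{j2^js_j}\,1_{(0,s_j)} .
\]
Then $\no{W}_Z\ge\sum1/j=\infty$. For $s_j\le t<s_{j-1}$ we have $\beta(t)\le2^{1-j}/j$, so $\mathcal D(W)^2\le C\sum1/j^2<\infty$. By Theorem~\ref{break.thm}, the map with nonlinearity $W-\int W\notin Z$ has an absolutely continuous invariant measure.

\end{document}
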